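\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Universality of accelerating fronts]
{Universality of accelerating fronts in semilinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
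We describe the large-time behavior of fronts in solutions of $\Box u+V'(u)=0$ in up to three space dimensions, where $V$ is a quartic potential with two wells of unequal depth. The data are smooth and equal to the false vacuum outside a compact set, and are otherwise arbitrary. We prove that either $\int |Du|^2$ stays bounded on average in time, or the true vacuum fills the forward light cone. In the second case, which includes every solution of negative energy, the front converges in every direction, after Lorentz boosts, to a single copy of Coleman's bubble.
\end{abstract}

\maketitle

\section{introduction}

The subject of this paper is the large-time behavior of the equation
\beq\label{nlw}
u_{tt}-\Delta u+V'(u)=0,\qquad V'(u)=u(1-u)\Big(1-\frac u\alpha\Big),\quad V(0)=0,
\eeq
on $\R^{1+n}$, where $n\le 3$ and $0<\alpha<\frac12$. The potential has wells at $0$ and $1$, with $V(1)<V(0)$. In cosmology these states are called the false and the true vacuum. Coleman \cite{Col} found a Lorentz-invariant solution $G(|x|^2-t^2)$ in which a bubble of true vacuum expands with constant proper acceleration, and proposed it as the description of the decay of a false vacuum.

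We show that this special solution governs {\em every} front that escapes to infinity from smooth, compactly supported data. Such data may contain several bubbles of any shape, together with any amount of radiation. We prove that there are only two possibilities. Either $\int|Du|^2dx$ is bounded on average in time, or the true vacuum fills the light cone. In the second case the wall converges, in each direction $\omega$, to the wall of one Coleman bubble. The position of that bubble is determined by a differentiable function $f(\omega)$ on the sphere. There is no small parameter and no assumption of symmetry.

\smallskip

Accelerating fronts for \eqref{nlw} were constructed by Galv\~ao-Sousa and Jerrard \cite{GJ}, building on \cite{J} and partial results in \cite{BNO}. They consider the thin-wall limit $\alpha\to\frac12$, with well-prepared data and a bounded interval of rescaled time, and show that the front follows a timelike hypersurface of constant mean curvature. For wells of equal depth, sharper finite-time results are in \cite{ESJ,dPJM}, and the stability of a planar front in three dimensions is proved in \cite{Cuc}. For the limiting geometric equation, Wong \cite{Wong} proved that small perturbations of the expanding hyperboloid exist globally but need not approach any one hyperboloid; see \cite{GV} for the linear theory. This is why $f$ must be allowed to depend on the direction. The results that we know about the eventual fate of large solutions of \eqref{nlw} are numerical or formal; see \cite{AS} for $n=1$ and \cite{CMS} for radial solutions with $n=2,3$.

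Our theorem is a hyperbolic counterpart of the theorems of Fife and McLeod \cite{FM} on convergence to travelling fronts, and of Aronson and Weinberger \cite{AW} on spreading, for bistable parabolic equations. Those rest on the maximum principle. Their analogs for damped wave equations \cite{GaJo,Ris} rest on the dissipation of energy. Equation \eqref{nlw} has neither. We use instead the fact that the boost energy of a half-space is convex along light rays; see Remark \ref{keypoint}. Convexity of this kind is familiar in relativity, see for example Wall \cite{Wall}. The function $f$ then plays a role like that of the blow-up surface in the work of Merle and Zaag \cite{MZ}.

Several other ideas are borrowed. Unique continuation from a pair of null hypersurfaces is due to Ionescu and Klainerman \cite{IK}. Our weighted estimate is a form of the red-shift estimate of Dafermos and Rodnianski \cite{DR}. The reduction of asymptotic stability to Liouville theorems follows Martel and Merle \cite{MM}. The exclusion of multi-solitons by their mutual attraction is known for the damped Klein--Gordon equation \cite{CMYZ,CD}.

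\smallskip

In Section \ref{S:simple} we recall Coleman's solution and explain the main idea in one dimension. The theorem is stated in Section \ref{S:statement}. Section \ref{S:adapted} contains the a priori estimates and introduces the coordinates used afterwards. In Section \ref{S:limits} we show that the boosted solutions split into finitely many bubbles, and in Section \ref{S:weighted} that there is only one. Section \ref{S:proof} completes the proof, except for two rigidity results for linear equations, which are proved in Section \ref{S:rigid}.

\section{the simplest expanding solution}\label{S:simple}

\subsection{the profile}
We use the following known facts about the equation
\beq\label{bounce}
\Delta Q=V'(Q)\qquad\mbox{in }\R^{n+1}.
\eeq
Up to translation it has exactly one positive solution that tends to $0$ at infinity. This solution is radially decreasing and real-analytic, $0<Q<1$, and
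\beq\label{kernel}
\ker_{L^2}(-\Delta+V''(Q))=\operatorname{span}\{\partial_1Q,\dots,\partial_{n+1}Q\}.
\eeq
After rescaling, this is \cite[Theorem 2]{LR} with $p=3$, $q=2$ and $\mu=\alpha/(1+\alpha)^2<\mu_*=\frac29$. Moreover, for some $c>0$, see \cite{GNN},
\beq\label{decay}
Q(r)\sim -Q'(r)\sim c\,r^{-n/2}e^{-r}\qquad\mbox{as }r\to\infty .
\eeq

Define $G(r^2)=Q(r)$. Then $G$ is analytic on $[0,\infty)$ and
\beq\label{Gode}
4\sigma G''(\sigma)+2(n+1)G'(\sigma)=V'(G(\sigma)).
\eeq
For $p(s)=G(-s^2)$ this reads $p''+\frac ns p'+V'(p)=0$, so that $\frac12p'^2+V(p)$ is nonincreasing. Hence $G$ extends to an analytic solution of \eqref{Gode} on $\R$, with $G$ and $G'$ bounded. The function $G(|x|^2-t^2)$ solves \eqref{nlw}. It and its translates are {\em Coleman's bubbles}.

\subsection{the energy of the wall}
The next identity expresses the fact that all the energy released by the false vacuum goes into the wall. We write $\Lambda:=-V(1)>0$.

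\begin{lemma}\label{L.latent}
$2n\int_\R G'(\sigma)^2\,d\sigma=\Lambda$.
\end{lemma}

\begin{proof}
Multiplying \eqref{Gode} by $G'$ gives $V(G)-2\sigma G'^2=-2n\int_\sigma^\infty G'^2$. For $\sigma=-s^2$ the left-hand side is $\frac12p'^2+V(p)$. This therefore decreases to a limit $E_\infty\in[V(1),0)$, and $\int_1^\infty p'^2\,ds/s<\infty$. The only critical point of $V$ in $\{V<0\}$ is $1$. If $E_\infty>V(1)$, then every limit of translates $p(s_k+\cdot)$, $s_k\to\infty$, is a nonconstant solution of $p''+V'(p)=0$. Then $\int_s^{s+1}p'^2\ge c>0$ for all large $s$, a contradiction. So $E_\infty=V(1)$.
\end{proof}

\subsection{a convex quantity}
Let $n=1$, let $u$ be a smooth solution with compactly supported data, and put
\[
K(t,z)=2\int_z^\infty(x-z)\Big(\tfrac12u_t^2+\tfrac12u_x^2+V(u)\Big)dx .
\]
In the variables $a=t+z$, $b=t-z$ one has
\[
K_{aa}=2u_a^2,\qquad K_{bb}=2u_b^2,\qquad K_{ab}=-V(u).
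\]

\begin{remark}\label{keypoint}
The energy density has no sign, but $K$ is convex along every light ray. On an outgoing ray $b=\mbox{const}$ it therefore either decreases or grows at least linearly. On the {\em last} ray where it decreases, we get at no cost a boost-invariant bound for $K$ and the dissipation estimate $\int^\infty a\,u_a^2\,da<\infty$. For Coleman's bubble the last ray is $b=0$, and $u_a$ vanishes there. We will show that these two estimates force a general solution to converge to a bubble. In higher dimensions, rays are replaced by null hyperplanes.
\end{remark}

\section{statement of main theorem}\label{S:statement}

\subsection{the Cauchy problem}
From now on $1\le n\le3$, and $u$ solves \eqref{nlw} with $(u,u_t)|_{t=0}\in C_c^\infty(\R^n)^2$. It is classical that $u$ is global and smooth, see \cite{Jor}, and depends continuously on its data in $H^1\times L^2$. We fix $R\ge1$ such that
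\beq\label{support}
u(t,x)=0\qquad\mbox{if }|x|\ge|t|+R .
\eeq
We write $|Du|^2=u_t^2+|\nabla u|^2$ and $e(u)=\frac12|Du|^2+V(u)$. The energy $E=\int e(u)\,dx$ is conserved.

\subsection{the threshold function}
Given $\omega\in S^{n-1}$, write $x=z\omega+y$ with $y\in\omega^\perp\cong\R^{n-1}$. The symbols $\|\cdot\|$ and $\|\cdot\|_{H^1}$ denote the $L^2$ and $H^1$ norms {\em in the variable $y$ only}. When $n=1$ there is no $y$: integration over $\R^0$ is evaluation, and gradients in $y$ or $\omega$ are zero. Let
\[
P(t,z,\omega):=\int_{\{x\cdot\omega>z\}}\Big(\tfrac12(u_t+\omega\cdot\nabla u)^2+\tfrac12|\nabla_yu|^2+V(u)\Big)(t,x)\,dx .
\]
This is the energy of a half-space minus its momentum in the direction $\omega$. We define
\beq\label{f.def}
f(\omega):=\sup\{s\in\R:\ P(t,t-s,\omega)\ge0\mbox{ for all }t\in\R\}.
\eeq
When $f(\omega)$ is finite we use the null coordinates
\beq\label{ab}
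a=t+z,\qquad b=t-z-f(\omega),
\eeq
and regard $u$ as a function of $(a,b,y)$. Its Lorentz boosts in the direction $\omega$ are
\[
u_\lambda(a,b,y):=u(\lambda a,b/\lambda,y),\qquad\lambda>0 .
\]
For every $\xi\in\omega^\perp$, the function $G(|y-\xi|^2-ab)$ is a Coleman bubble that is invariant under these boosts.

\subsection{main theorem}

\begin{theorem}\label{T.main}
Exactly one of the following alternatives holds.

\smallskip
{\bf (A)} $f\equiv+\infty$, and there is a constant $C$ such that
\beq\label{bounded}
\int_0^T\!\!\int_{\R^n}|Du|^2\,dx\,dt\le C(1+T)\qquad\mbox{for all }T>0 .
\eeq

{\bf (B)} $f$ is bounded, and differentiable at every point of $S^{n-1}$. For every $\omega\in S^{n-1}$, the bubble $u_\infty(a,b,y):=G(|y+\nabla f(\omega)|^2-ab)$ satisfies
\beq\label{H1conv}
u_\lambda\to u_\infty\quad\mbox{in }H^1(\cK\times\omega^\perp)\mbox{ as }\lambda\to\infty
\eeq
for every compact set $\cK\subset\{(a,b):a>0\}$, and there is $\gamma>0$ such that for every $L\ge0$,
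\beq\label{rate}
\sup_{b\le L/a}\|u(a,b,\cdot)-u_\infty(a,b,\cdot)\|\le C_L\,a^{-\gamma}\qquad\mbox{for }a\ge1 .
\eeq
Moreover, if $C_1>\sup|f|$, then as $t\to\infty$,
\beq\label{spread}
\int_{\R^n}|u-\mathbf 1_{\{|x|<t\}}|^2\,dx+\int_{\{|x|<t-C_1\}}|Du|^2\,dx=o(t^n).
\eeq

Alternative {\rm (B)} holds if and only if $P$ takes a negative value.
\end{theorem}

\subsection{discussion}
For $z\le-R$ we have $P(0,z,\omega)=E+\int u_t\,\omega\cdot\nabla u\,dx$. Thus (B) holds whenever the energy is smaller than the length of the momentum, and in particular whenever $E<0$. The criterion also shows that (B) is stable under perturbations of the data that are small in $H^1\times L^2$.

In the original variables, \eqref{rate} says that near the ray $x=r\omega$ the solution looks like
\[
G\big(2t\,(r-t+f(\omega))+|\nabla f(\omega)|^2\big).
\]
So the wall has thickness of order $1/t$ and lies within $O(1/t)$ of $r=t-f(\omega)$. One might expect that data made of two colliding bubbles would produce a function $f$ with a corner, and two bubbles in the corresponding direction. The theorem shows that this never happens.

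The constants in \eqref{rate} depend on $u$ and $\omega$. We do not claim that the convergence is uniform in $\omega$, or that $\nabla f$ is continuous. In case (A) we prove nothing beyond \eqref{bounded}.

\subsection{about the nonlinearity}
The model equation $\e\Box u+\frac1\e(u^2-1)(2u-\e\kappa)=0$ of \cite{GJ} has two wells, the one at $-1$ being deeper, exactly when $0<\e\kappa<2$. Substituting $1-2u$ for $u$ and rescaling spacetime turns it into \eqref{nlw} with $\alpha=(2-\e\kappa)/4$. Theorem \ref{T.main} thus covers this whole range of parameters.

We record the estimates on $V$ that we need. For a function $\psi$ of $y$, let $\|\psi\|_*$ be the supremum of its $L^2$ norms over all unit cubes. Since $n-1\le2$, Ladyzhenskaya's inequality on each cube gives
\beq\label{GN}
\int\psi^4\,dy\le C\|\psi\|_*^2\|\psi\|_{H^1}^2,\qquad\int|\psi|^3\,dy\le C\|\psi\|_*\|\psi\|_{H^1}^2 .
\eeq
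Put $W[\psi]=\int(\frac12|\nabla_y\psi|^2+V(\psi))\,dy$. As $V(s)\ge-Cs^2$ and $V(s)\ge\frac38s^2-Cs^4$, there is $\delta>0$, fixed from now on, such that
\begin{align}
W[\psi]&\ge\tfrac12\|\psi\|_{H^1}^2-C\|\psi\|^2&&\mbox{for all }\psi,\label{Wlower}\\
W[\psi]&\ge\tfrac14\|\psi\|_{H^1}^2&&\mbox{if }\|\psi\|_*\le\delta .\label{Wsmall}
\end{align}

\section{the boost energy and an adapted coordinate system}\label{S:adapted}

\subsection{the boost energy}\label{ss:K}
Fix $\omega$. In this subsection $f(\omega)$ may be infinite, and we take $a=t+z$, $b=t-z$. Equation \eqref{nlw} becomes
\[
4u_{ab}-\Delta_yu+V'(u)=0 .
\]
Define functions of $(a,b)$ by $A=2\|u_a\|^2$, $B=2\|u_b\|^2$ and $W=W[u(a,b,\cdot)]$. Multiplying the equation by $u_a$ and by $u_b$, we find
\beq\label{cons}
A_b+W_a=0,\qquad B_a+W_b=0 .
\eeq
By \eqref{support}, $u$ vanishes in the quadrant $\{a\ge R,\ b\le-R\}$. Hence there is a unique smooth function $K$ on $\R^2$ that vanishes in this quadrant and satisfies
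\beq\label{Hess}
K_{aa}=A,\qquad K_{ab}=-W,\qquad K_{bb}=B .
\eeq
Integrating along $t=\mbox{const}$, where $\partial_z=\partial_a-\partial_b$, gives
\beq\label{KP}
K_a=-P(t,z,\omega),\qquad K=2\int(x\cdot\omega-z)_+\,e(u)(t,x)\,dx .
\eeq
Integrating along $a=\mbox{const}\ge R$ gives
\beq\label{Knull}
K_b=\int_{-\infty}^bB\,db',\qquad K=\int_{-\infty}^b(b-b')B\,db',\qquad-K_a=\int_{-\infty}^bW\,db' .
\eeq

\begin{lemma}\label{L.f}
The function $f$ is upper semicontinuous, and $f\ge-R$. For $b\in\R$, we have $K_a(a,b)\le0$ for all $a$ if and only if $b\le f(\omega)$.
\end{lemma}

\begin{proof}
By \eqref{Knull}, $K$ is nonnegative and nondecreasing in $b$ when $a\ge R$. By convexity, $K_a(\cdot,b)\le0$ on $\R$ if and only if $K(\cdot,b)$ is bounded on $[R,\infty)$. So if $b$ has this property then so does every smaller number, and $b=-R$ has it. Since $P$ is continuous, the set of pairs $(\omega,b)$ with this property is closed. The lemma follows from \eqref{f.def} and \eqref{KP}.
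\end{proof}

\subsection{a priori estimates}
From here to the end of Section \ref{ss:conv} we fix $\omega$ with $f(\omega)<\infty$ and use the coordinates \eqref{ab}. Thus $K_a(\cdot,b)\le0$ exactly when $b\le0$. Let $a_0=2R$.

\begin{proposition}\label{P.apriori}
There are a constant $C$, constants $M(\eta)$ for $\eta>0$, and a function $\epsilon(a)$ tending to $0$ as $a\to\infty$, such that for $a,a'\ge a_0$ and $b,b'\le0$,
\begin{gather}
0\le-K_a\le C/a,\qquad0\le K_b\le Ca,\qquad\|u(a,b)\|\le C,\label{ap1}\\
\|u(a,b)\|<\eta\qquad\mbox{if }a|b|\ge M(\eta),\label{ap2}\\
\int_{-\infty}^0\big(|b|B+a\|u\|_{H^1}^2\big)\,db\le C,\qquad\int_{a_0}^a\|u(s,b)\|_{H^1}^2\,ds\le Ca,\label{ap3}\\
\int_a^\infty A(s,b)\,ds\le\frac{\epsilon(a)}a+C|b|,\label{ap4}\\
\|u(a,b)-u(a',b')\|^2\le C|\log(a/a')|+Ca|b-b'| .\label{ap5}
\end{gather}
If $f$ is bounded, then $C$ and $M(\eta)$ can be chosen independent of $\omega$.
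\end{proposition}

\begin{proof}
{\bf Step 1.} Let $K_0=K(R,0)$. Then $0\le K\le K_0$ for $a\ge R$, $b\le0$, and $K_a\to0$ as $a\to\infty$. In the identity
\[
K(R,b)=K(a,b)-(a-R)K_a(a,b)+\int_R^a(s-R)A(s,b)\,ds
\]
all three terms on the right are nonnegative. With \eqref{Knull}, this yields
\beq\label{basic}
-K_a\le\frac{2K_0}a,\qquad\int_{a_0}^\infty aA\,da\le2K_0,\qquad\int_{-\infty}^0|b|B\,db\le K_0 .
\eeq
By the Cauchy--Schwarz inequality,
\beq\label{logholder}
\|u(a,b)-u(a',b)\|^2\le K_0|\log(a/a')|,\qquad\|u(a,b)-u(a,b')\|^2\le K_0|\log(b/b')|,
\eeq
where $b,b'<0$ in the second estimate. Also, for a rectangle in $\{a\ge R,\ b\le0\}$,
\beq\label{rect}
\int_{a_1}^{a_2}\!\!\int_{b_1}^{b_2}W=K(a_1,b_2)-K(a_2,b_2)+K(a_2,b_1)-K(a_1,b_1)\le K_0 .
\eeq

{\bf Step 2: proof of \eqref{ap2}.} We may assume $\eta\le\delta/2$. Suppose $\|u(a,b)\|=\eta$ with $b<0$. By \eqref{logholder} there is $\kappa=\kappa(\eta,K_0)>0$ such that $\eta/2\le\|u\|\le\delta$ on $[a,(1+\kappa)a]\times[(1+\kappa)b,b]$. Then \eqref{Wsmall} and \eqref{rect} give $\eta^2\kappa^2a|b|\le16K_0$. So $\|u(a,\cdot)\|$ omits the value $\eta$ on $(-\infty,-M(\eta)/a]$ if $M(\eta)$ is large. Since it is continuous and vanishes for very negative $b$, \eqref{ap2} follows.

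{\bf Step 3: proof of \eqref{ap1} and \eqref{ap5}.} For $\kappa>0$, \eqref{ap2} and \eqref{logholder} bound $\|u(a,-\kappa/a)\|$ independently of $a$. Since $K_b(a,0)=2\int_{-\infty}^0\|u_b\|^2db$, it follows that
\[
\|u(a,0)\|^2\le C_\kappa+\frac\kappa a\,K_b(a,0).
\]
By \eqref{Hess} and \eqref{Wlower}, $\partial_aK_b\le C\|u\|^2$. Taking $\kappa$ small, we get
\[
\partial_aK_b(a,0)\le C+\frac1{2a}K_b(a,0),
\]
and hence $K_b(a,b)\le K_b(a,0)\le Ca$. This and \eqref{logholder} imply \eqref{ap5}. Then \eqref{ap2} and \eqref{ap5} give $\|u\|\le C$.

{\bf Step 4: proof of \eqref{ap3} and \eqref{ap4}.} We now know that $W\ge\frac14\|u\|_{H^1}^2-C$, and the constant can be dropped when $a|b|\ge M(\delta)$. So \eqref{ap3} follows from \eqref{basic} and
\[
\int_{-\infty}^0W\,db=-K_a(a,0)\le\frac Ca,\qquad\int_{a_0}^aW(s,b)\,ds\le K_b(a_0,b)\le C .
\]
Let $\epsilon(a)=\int_a^\infty sA(s,0)\,ds$, which tends to $0$ by \eqref{basic}. Then
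\[
\int_a^\infty A(s,b)\,ds=-K_a(a,b)=-K_a(a,0)-\int_b^0W\,db'\le\frac{\epsilon(a)}a+C|b| .
\]

The constants depend only on $R$ and on upper bounds for $K_0$ and $K_b(a_0,0)$. By \eqref{KP} these bounds are uniform in $\omega$ if $f$ is bounded.
\end{proof}

\subsection{the solution is not small near the threshold}
So far we have used only that $K_a\le0$ for $b\le0$. Now we use that this fails for $b>0$.

\begin{lemma}\label{L.notsmall}
There is $\Theta>1$, independent of $\omega$ if $f$ is bounded, with the following property. For every $a_1\ge a_0$ there is a point with $a_1\le a\le\Theta a_1$ and $-M(\delta)/a\le b\le0$ at which $\|u(a,b)\|_*\ge\delta$.
\end{lemma}

\begin{proof}
Let $a_2=\Theta a_1$ and suppose that there is no such point. By \eqref{ap2} and \eqref{Wsmall}, $W\ge0$ on $[a_1,a_2]\times(-\infty,0]$. Hence $K_b(a_2,0)\le K_b(a_1,0)\le Ca_1$, while $|K_a(a_2,0)|\le C/a_2$. For large $\Theta$ we thus have $8|K_a|K_b<\delta^4$ at $(a_2,0)$. By continuity there is $b_1>0$ such that the same inequality holds at $(a_2,b_1)$, and $\|u(a_2,b)\|_*<\delta$ for all $b\le b_1$.

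Now let $a$ increase from $a_2$. As long as $\|u(a,b)\|_*\le\delta$ for all $b\le b_1$, the quantities $-K_a(a,b_1)$ and $K_b(a,b_1)$ are nonnegative and nonincreasing, by \eqref{Wsmall}, \eqref{Hess} and \eqref{Knull}. For such $a$ and for $b\le b_1$,
\[
\|u(a,b)\|^4\le4\int_{-\infty}^{b_1}\|u\|^2\,db'\int_{-\infty}^{b_1}\|u_b\|^2\,db'\le8\,(|K_a|K_b)(a,b_1)<\delta^4 .
\]
So the bound $\|u\|_*\le\delta$ persists for all $a\ge a_2$. Thus $K_a(\cdot,b_1)\le0$ on $[a_2,\infty)$, and so on $\R$ by convexity. This contradicts Lemma \ref{L.f}.
\end{proof}

\subsection{change of variables}
For $a>0$ let
\[
\tau=\log a,\qquad\beta=-ab,\qquad\phi(\tau,\beta,y)=u(a,b,y).
\]
Boosts become translations in $\tau$, and the equation becomes
\beq\label{phieq}
4\phi_{\tau\beta}=\cL_0\phi+V'(\phi),\qquad\cL_0\phi:=-4(\beta\phi_\beta)_\beta-\Delta_y\phi .
\eeq
By \eqref{ap1} and \eqref{ap3},
\beq\label{phibound}
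\int_0^\infty\big((1+\beta)\|\phi_\beta\|^2+\|\phi\|_{H^1}^2\big)\,d\beta\le C\qquad\mbox{for }\tau\ge\log a_0 .
\eeq
Let $\la\cdot,\cdot\ra$ be the inner product of $\cH=L^2((0,\infty)\times\R^{n-1},d\beta\,dy)$. We identify a function of $(\beta,y)$, $\beta>0$, with a function of $X=(X',y)\in\R^2\times\R^{n-1}$ by setting $\beta=|X'|^2$. Then $dX=\pi\,d\beta\,dy$, and $\cL_0$ is $-\Delta_X$ away from the axis $\{X'=0\}$.

The bubbles are the stationary solutions
\[
q_\xi(\beta,y):=G(\beta+|y-\xi|^2),\qquad q:=q_0 .
\]
For $\beta\ge0$ we have $q_\xi=Q(X-\xi)\le Ce^{-|X-\xi|}$. By \eqref{decay} and \eqref{Gode}, the first and second derivatives of $q_\xi$ in $(\beta,y)$ are bounded there by $Cq_\xi$. Integration by parts gives
\beq\label{mu}
\la q_\beta,\nabla_yq\ra=0,\qquad\la q_\beta,\nabla_y^2q\ra=-\big(\la\partial_{y^i}q_\beta,\partial_{y^j}q\ra\big)_{ij}=\mu I,
\eeq
where $\mu=\frac12\|\partial_{y^1}q(0,\cdot)\|^2>0$. (If $n=1$, these statements are empty.)

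\section{limits of boosted solutions}\label{S:limits}

\subsection{rigidity}
Let $\Omega$ be the wedge $\{a>0,\ b<0\}\subset\R^{1+n}$. The next result is proved in Section \ref{S:rigid}.

\begin{proposition}\label{P.ucp}
Suppose that $\Box v+pv=0$ in $\Omega$ in the sense of distributions, and that $\|v(a,b)\|^2\le Ca|b|$. Assume that either
\begin{itemize}
\item[(i)] $p$ is real-analytic on $\R^{1+n}$, or
\item[(ii)] $v\in H^1$ and $p\in L^\infty_bL^3_{a,y}$ on every bounded subset of $\Omega$.
\end{itemize}
Then $v=0$.
\end{proposition}

\begin{proposition}\label{P.limits}
Let $\tau_k\to\infty$ and $y_k\in\R^{n-1}$. Along a subsequence, $\phi(\tau_k+\tau,\beta,y+y_k)$ converges either to $0$ or to some $q_\xi$. The convergence is in $L^2_{loc}(dy)$, locally uniformly for $\tau\in\R$ and $\beta\ge0$.
\end{proposition}

\begin{proof}
Let $v_k(a,b,y)=u_{\lambda_k}(a,b,y+y_k)$ with $\lambda_k=e^{\tau_k}$. The estimates of Proposition \ref{P.apriori} hold for $v_k$, with $a_0/\lambda_k$ in place of $a_0$ and $\epsilon(\lambda_ka)$ in place of $\epsilon(a)$. So $v_k$ is bounded in $H^1$ on compact subsets of $\{a>0,\ b\le0\}$, and is equicontinuous in $(a,b)$ with values in $L^2(dy)$. A subsequence converges in the stated sense to a weak solution $v$ of \eqref{nlw} in $\Omega$. For all $a>0$ and $b\le0$,
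\[
\int_{-\infty}^0\|v_b\|^2\,db\le Ca,\qquad\int_0^\infty\|v_a\|^2\,da\le C|b|,\qquad\int_0^a\|v(s,b)\|_{H^1}^2\,ds\le Ca .
\]
In particular $v(a,0,y)=v_0(y)$ is independent of $a$, and $\|v(a,b)-v_0\|^2\le Ca|b|$. On bounded subsets of $\Omega$, $v$ belongs to $H^1$ and to $L^\infty_bH^1_{a,y}\subset L^\infty_bL^6_{a,y}$.

Let $\tilde v$ be any boost of $v$. The difference $\tilde v-v$ satisfies the hypotheses of Proposition \ref{P.ucp}(ii), with $|p|\le C(1+v^2+\tilde v^2)$. Hence $\tilde v=v$, that is, $v=\Phi(\beta,y)$.

By \eqref{phibound}, $\Phi\in H^1(\R^{n+1})$. It solves \eqref{bounce} away from the axis. The axis has zero capacity and $V'(\Phi)\in H^{-1}$, because $n+1\le4$, so $\Phi$ solves \eqref{bounce} everywhere. Testing with $\min(\Phi,0)$ and $(\Phi-1)_+$ shows that $0\le\Phi\le1$. Thus $\Phi$ is smooth and tends to $0$ at infinity, and by the maximum principle it is zero or positive. In the second case it is a translate of $Q$, whose center lies on the axis by symmetry.
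\end{proof}

\subsection{decomposition into bubbles}

\begin{lemma}\label{L.decomp}
There are $J\ge1$ and smooth curves $\xi_1(\tau),\dots,\xi_J(\tau)$ in $\R^{n-1}$, defined for large $\tau$, with the following properties. Put
\[
q_j=q_{\xi_j(\tau)},\qquad U=\sum_jq_j,\qquad w=\phi-U,\qquad d=\min_{i\ne j}|\xi_i-\xi_j|,
\]
with $d=\infty$ if $J=1$. Then $\la\phi_\beta,\nabla_yq_j\ra=0$, and as $\tau\to\infty$,
\beq\label{decomp}
d\to\infty,\qquad\sup_{\beta\ge0}\|w(\tau,\beta)\|_*\to0,\qquad\la\phi_\beta,\nabla_y^2q_j\ra\to\mu I .
\eeq
\end{lemma}

\begin{proof}
Define
\[
\Psi(\tau,\xi)=\la\phi_\beta,\nabla_yq_\xi\ra,\qquad\Gamma(\tau,\xi)=\la\phi,q_\xi\ra/\la q,q\ra,
\]
and let $\Psi_0(\xi),\Gamma_0(\xi)$ be the same expressions with $q$ in place of $\phi$. By \eqref{mu}, $\Psi_0(0)=0$ and $D\Psi_0(0)=-\mu I$. Also $\Gamma_0(0)=1$, $\Gamma_0<1$ elsewhere, and $\Gamma_0\to0$ at infinity. So we can fix $c_*\in(0,1)$ such that $0$ is the only zero of $\Psi_0$ in $\{\Gamma_0\ge c_*\}$. Let
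\[
\Xi=\{(\tau,\xi):\Psi(\tau,\xi)=0,\ \Gamma(\tau,\xi)\ge c_*\}.
\]

Suppose $(\tau_k,y_k)\in\Xi$ and $\tau_k\to\infty$. By \eqref{phibound}, the functions $\phi(\tau_k,\cdot,\cdot+y_k)$ and their $\beta$-derivatives are bounded in $\cH$. By the choice of $c_*$, the limit in Proposition \ref{P.limits} can only be $q$. Hence $\Gamma(\tau_k,y_k)\to1$, and $\Psi(\tau_k,y_k+\cdot)\to\Psi_0$ in $C^1_{loc}$. Conversely, if $\phi(\tau_k,\cdot,\cdot+y_k)\to q$, then by the inverse function theorem $\Xi$ contains a point $(\tau_k,y_k+o(1))$.

It follows that for large $\tau$ the closed set $\Xi$ is locally a smooth graph over the $\tau$ axis. It is bounded over bounded intervals, by \eqref{support}. So it consists, for large $\tau$, of finitely many disjoint graphs $\xi_j(\tau)$, and the last limit in \eqref{decomp} holds. If $\xi_i-\xi_j$ stayed bounded along a sequence $\tau_k\to\infty$ for some $i\ne j$, it would tend to $0$, since the limits about both points are $q$. This is impossible because $\Psi(\tau_k,\cdot)$ is injective in a ball of fixed radius about $\xi_j$. Thus $d\to\infty$.

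Now take any $\tau_k\to\infty$ and $y_k$, and pass to a subsequence. If $y_k$ stays at a bounded distance from some $\xi_j(\tau_k)$, then the translates of $\phi$ and $U$ by $y_k$ have the same limit. If its distance from every $\xi_j(\tau_k)$ tends to infinity, then both tend to $0$. Hence $\|w\|_*\to0$ uniformly for bounded $\beta$, and \eqref{ap2} takes care of large $\beta$. Finally, $J\ge1$ by Lemma \ref{L.notsmall}.
\end{proof}

\section{weighted energy estimates near the bubbles}\label{S:weighted}

The goal of this section is the following result.

\begin{proposition}\label{P.one}
There are $\xi\in\R^{n-1}$ and $\gamma>0$ such that $\sup_{\beta\ge0}\|\phi(\tau,\beta)-q_\xi(\beta)\|\le Ce^{-\gamma\tau}$ for all large $\tau$.
\end{proposition}

We keep the notation of Lemma \ref{L.decomp}. Throughout, $\tau$ is large, and $o(1)$ refers to the limit $\tau\to\infty$. Let $\chi(\beta)=(1+\beta)^{1/2}$ for $\beta\ge0$, and
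\begin{gather*}
m(\tau)=\int_0^\infty\chi\|w_\beta\|^2\,d\beta,\qquad h(\tau)=\int_0^\infty\chi^{-1}\|w\|_{H^1}^2\,d\beta,\\
\ell(\tau)=\la\chi Uw,w\ra,\qquad\rho(\tau)=e^{-3d/4}.
\end{gather*}
Let $\cX$ be the Hilbert space of functions of $(\beta,y)$ whose squared norm is $m+h$. From \eqref{phibound}, \eqref{decomp} and \eqref{GN} we have
\beq\label{mhl}
m+h\le C,\qquad\ell\le Ch,\qquad\ell=o(1),\qquad\la\chi U,|w|^3\ra\le o(1)h .
\eeq
For distinct $i,j,k$, the triangle inequality gives
\beq\label{overlap}
q_iq_j\le C\rho\,e^{-|X-\xi_j|/4},\qquad\la q_iq_j,q_k\ra\le Ce^{-4d/3};
\eeq
for the second bound, note that $|X-\xi_i|+|X-\xi_j|+|X-\xi_k|\ge\frac32d$.

\subsection{differential energy inequality}
By \eqref{phieq},
\beq\label{weq}
4w_{\tau\beta}=\cL_0w+V''(U)w+\cN+\cR,
\eeq
where
\begin{align*}
\cN&=V'(U+w)-V'(U)-V''(U)w=O(w^2+|w|^3),\\
\cR&=V'(U)-\sum_jV'(q_j)+4\sum_j\dot\xi_j\cdot\nabla_y\partial_\beta q_j .
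\end{align*}

\begin{lemma}\label{L.diff}
Let $\cF_j=\la V'(U)-\sum_kV'(q_k),\nabla_yq_j\ra$. Then $\dot\xi_j=o(1)$, and
\begin{gather}
4\mu\dot\xi_j=\cF_j+O(m+h+\rho^2),\label{xidot}\\
\|\chi^{1/2}\cR\|_\cH\le C\rho+o(1)h^{1/2},\label{Rest}\\
m'+c(m+h)\le C(\ell+\rho^2).\label{diffineq}
\end{gather}
\end{lemma}

\begin{proof}
{\bf Step 1.} Differentiate $\la\phi_\beta,\nabla_yq_j\ra=0$, and use \eqref{phieq} and $(\cL_0+V''(q_j))\nabla_yq_j=0$. Integration by parts produces no boundary term at $\beta=0$, so
\[
4\la\phi_\beta,\nabla_y^2q_j\ra\,\dot\xi_j=\cF_j+\la\cN+(V''(U)-V''(q_j))w,\nabla_yq_j\ra .
\]
The matrix $\la\phi_\beta,\nabla_y^2q_j\ra$ tends to $\mu I$, and differs from it by $O(m^{1/2}+\rho)$. By \eqref{mhl} and \eqref{overlap}, $\cF_j=O(\rho)$ and the last term is at most $C\ell+o(1)h+C\rho h^{1/2}$. Hence
\[
|\dot\xi_j|\le C(\rho+\ell)+o(1)h\le\min\{C(\rho+h),\ C\rho+o(1)h^{1/2}\}.
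\]
This gives $\dot\xi_j=o(1)$, \eqref{xidot} and \eqref{Rest}.

{\bf Step 2.} Let
\[
H(\tau,\beta)=\int\Big(\tfrac12|\nabla_yw|^2+V(U+w)-V(U)-V'(U)w\Big)dy .
\]
Then
\[
H_\beta=\int\big[(-\Delta_yw+V''(U)w+\cN)\,w_\beta+U_\beta\cN\big]\,dy .
\]
Multiply \eqref{weq} by $\chi w_\beta$ and integrate over $\beta>-L$. Here $L=0$. For later use we note that the computation is valid for any $L\ge0$ and any positive Lipschitz extension of $\chi$ to $[-L,0]$. The term $-4(\beta w_\beta)_\beta$ contributes the boundary term $-2L\chi\|w_\beta\|^2\le0$, which we drop. We obtain
\begin{multline}\label{redshift}
2\frac d{d\tau}\int_{-L}^\infty\chi\|w_\beta\|^2\,d\beta+2\int_{-L}^\infty(\chi-\beta\chi')\|w_\beta\|^2\,d\beta+(\chi H)\big|_{\beta=-L}+\int_{-L}^\infty\chi'H\,d\beta\\
\le\int_{-L}^\infty\!\!\int\chi\,(\cR w_\beta-U_\beta\cN)\,dy\,d\beta .
\end{multline}
For $\beta\ge0$ we have $\chi-\beta\chi'\ge\frac12\chi$, $\chi'=\frac12\chi^{-1}$ and $|U_\beta|\le CU$. Since $V''(U)\ge1-CU$, \eqref{GN} and \eqref{decomp} imply
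\[
H\ge\tfrac14\|w\|_{H^1}^2-C\int Uw^2\,dy .
\]
Also
\[
\int Uw^2\,dy\,\Big|_{\beta=0}=-\int_0^\infty\!\!\int(Uw^2)_\beta\,dy\,d\beta\le C\ell+C(\ell m)^{1/2}.
\]
Inserting these bounds, \eqref{mhl} and \eqref{Rest} into \eqref{redshift} with $L=0$, we arrive at \eqref{diffineq}.
\end{proof}

\subsection{stability of the profile}
The linearized equation has a growing solution, which comes from translating the bubble in $b$. We do not need to analyze it, because we already know that $w$ is small for all large $\tau$. The following statement, proved in Section \ref{S:rigid}, is enough.

\begin{proposition}\label{P.liouville}
Let $v$ satisfy $\sup_{s\in\R}\int_s^{s+1}\|v\|_\cX^2\,d\tau<\infty$ and
\beq\label{lin}
4v_{\tau\beta}=\cL_0v+V''(q)v\qquad\mbox{for }\tau\in\R,\ \beta>0,
\eeq
in the sense of distributions. Then $v=\zeta\cdot\nabla_yq$ for a constant vector $\zeta$.
\end{proposition}

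\begin{lemma}\label{L.decay}
There is $\gamma>0$ such that
\[
Y(\tau):=\int_\tau^{\tau+1}(m+h)\le C\big(\rho(\tau)^2+e^{-\gamma\tau}\big)\qquad\mbox{for all large }\tau .
\]
\end{lemma}

\begin{proof}
{\bf Step 1.} By \eqref{diffineq} and \eqref{mhl}, $Y\to0$, so we may assume that $Y\le1$ on $[\tau_0,\infty)$. If $J\ge2$ then $(\log\rho)'=o(1)$, and if $J=1$ then $\rho=0$.

Suppose the lemma is false. For each $k$ we can then choose $\sigma_k\ge k$ with
\[
Y(\sigma_k)\ge k\big(\rho(\sigma_k)^2+e^{-\sigma_k/k}\big),
\]
and so large that $|(\rho^2)'|\le\rho^2/k$ on $[\sigma_k/2,\infty)$. Let $\tau_k$ maximize $Y(\tau)e^{-2|\tau-\sigma_k|/k}$ over $\tau\ge\tau_0$, and put $Y_k=Y(\tau_k)$. Then
\[
1\ge Y_k\ge Y(\sigma_k)e^{2|\tau_k-\sigma_k|/k}.
\]
It follows that $|\tau_k-\sigma_k|\le\sigma_k/2$, and that
\beq\label{pick}
\rho(\tau_k)^2\le Y_k/k,\qquad Y(\tau_k+\tau)\le e^{2|\tau|/k}\,Y_k\quad\mbox{for }\tau\ge\tau_0-\tau_k .
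\eeq

For $T\ge1$, integrate \eqref{diffineq} from a time in $[\tau_k-T,\tau_k-T+1]$ at which $m\le Y(\tau_k-T)$. This gives
\[
Y_k\le Ce^{-cT}\,Y(\tau_k-T)+C\int_{\tau_k-T}^{\tau_k+1}(\ell+\rho^2)\,d\tau .
\]
Fix $T$ large. By \eqref{pick}, $\int_{\tau_k-T}^{\tau_k+1}\ell\ge cY_k$ for large $k$. Recall that $\dot\xi_j=o(1)$. So along a subsequence there is an index $j$ such that the functions
\[
v_k(\tau,\beta,y):=Y_k^{-1/2}\,w(\tau_k+\tau,\beta,y+\xi_j(\tau_k))
\]
satisfy
\beq\label{nontrivial}
\int_{-T}^1\la\chi qv_k,v_k\ra\,d\tau\ge c>0 .
\eeq

{\bf Step 2.} By \eqref{pick}, a subsequence of $v_k$ converges weakly in $L^2_{loc}(\R;\cX)$ to some $v$ with $\int_s^{s+1}\|v\|_\cX^2\le1$ for all $s$. Divide \eqref{weq} by $Y_k^{1/2}$. The translates of $U$ converge locally uniformly to $q$. The term containing $\cR$ tends to $0$ in $L^2_{loc}$, by \eqref{Rest} and \eqref{pick}. The term containing $\cN$ is $O(Y_k^{1/2})$ in $L^1_{loc}$, by \eqref{GN}. So $v$ solves \eqref{lin}, and $v=\zeta\cdot\nabla_yq$ by Proposition \ref{P.liouville}. On the other hand,
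\[
\la w_\beta,\nabla_yq_j\ra=-\sum_{i\ne j}\la\partial_\beta q_i,\nabla_yq_j\ra=O(\rho).
\]
Hence $\la v_\beta,\nabla_yq\ra=0$, and \eqref{mu} shows that $v=0$.

{\bf Step 3.} It remains to contradict \eqref{nontrivial}. Take test functions $\psi_1,\psi_2,\ldots$ in $C_c^\infty((0,\infty)\times\R^{n-1})$ that are dense in $\cH$. If $g\in\cX$ and $\la g_\beta,\psi_i\ra=0$ for all $i$, then $g$ is independent of $\beta$. Then $g=0$, because $\chi^{-1}$ is not integrable. The embedding of $\cX$ into $L^2(\chi q\,d\beta\,dy)$ is compact, by Rellich's theorem and the decay of $q$. By the usual contradiction argument, for every $\eta>0$ there are therefore $I_\eta$ and $C_\eta$ such that
\beq\label{ehrling}
\la\chi qg,g\ra\le\eta\|g\|_\cX^2+C_\eta\sum_{i\le I_\eta}\la g_\beta,\psi_i\ra^2\qquad\mbox{for all }g\in\cX .
\eeq
By \eqref{weq} and the bounds in Step 2, the functions $\tau\mapsto\la\partial_\beta v_k,\psi_i\ra$ are bounded in $W^{1,1}(-T,1)$ for each $i$. They converge weakly to $0$, and hence strongly in $L^2(-T,1)$. Applying \eqref{ehrling} to $v_k$ and integrating, with $\eta$ small, we contradict \eqref{nontrivial}.
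\end{proof}

\subsection{there is only one bubble}

\begin{proof}[Proof of Proposition \ref{P.one}]
{\bf Step 1.} Suppose that $J\ge2$. We compute the forces $\cF_j$. Let
\[
g(s)=s-V'(s)=s^2(1+\alpha-s)/\alpha,
\]
so that $g(Q)>0$ and $\cF_j=-\la g(U)-\sum_kg(q_k),\nabla_yq_j\ra$. Expand the polynomial $g$. Apart from $g'(q_j)\sum_{k\ne j}q_k$, every term, when multiplied by $q_j$, is bounded by a constant times $q_j^2q_k^2$ or $q_iq_jq_k$ with distinct indices. By \eqref{overlap} and an integration by parts,
\[
\cF_j=\sum_{k\ne j}\la g(q_j),\nabla_yq_k\ra+O(e^{-4d/3})=-\sum_{k\ne j}F(|\xi_j-\xi_k|)\,e_{jk}+O(e^{-4d/3}).
\]
Here $e_{jk}=(\xi_j-\xi_k)/|\xi_j-\xi_k|$ and, for any unit vector $e\in\R^{n+1}$,
\[
F(r)=-\frac1\pi\int_{\R^{n+1}}g(Q(X))\,(e\cdot\nabla Q)(X+re)\,dX .
\]
On $\{X\cdot e>-r\}$ the integrand is nonpositive. The rest of space contributes $O(e^{-2r})$. Keeping only $\{|X|\le1\}$ and using \eqref{decay}, we find that $F(r)\ge c\,r^{-n/2}e^{-r}$ for large $r$. So the bubbles attract each other.

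{\bf Step 2.} Let $D=\sum_{j<k}|\xi_j-\xi_k|$. Its gradient in $\xi_j$ is $D_j=\sum_{i\ne j}e_{ji}$. Since $|\cdot-\xi_i|$ is convex, $e_{jk}\cdot(e_{ji}-e_{ki})\ge0$ for $i\ne j,k$, and so $e_{jk}\cdot(D_j-D_k)\ge2$. By \eqref{xidot},
\begin{align*}
4\mu D'&=-\sum_{j<k}F(|\xi_j-\xi_k|)\,e_{jk}\cdot(D_j-D_k)+O(e^{-4d/3}+m+h)\\
&\le-c\,d^{-n/2}e^{-d}+C(e^{-4d/3}+m+h).
\end{align*}
Integrate over $[\tau,\tau+1]$, where $d$ changes by $o(1)$, and use Lemma \ref{L.decay}. Since $d\to\infty$, the first term dominates both $e^{-4d/3}$ and $\rho^2=e^{-3d/2}$. Hence $D(\tau+1)-D(\tau)\le Ce^{-\gamma\tau}$ for large $\tau$. So $D$ is bounded along the integers, although $D\ge d\to\infty$. This contradiction shows that $J=1$.

{\bf Step 3.} Now $\rho=0$, $\cF_1=0$ and $Y\le Ce^{-\gamma\tau}$. By \eqref{xidot}, $\xi_1(\tau)$ converges exponentially to some $\xi$. By \eqref{diffineq} and \eqref{mhl}, $m(\tau)\le CY(\tau-1)$. Finally,
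\[
\sup_{\beta\ge0}\|w\|^2\le2\int_0^\infty\|w\|\,\|w_\beta\|\,d\beta\le2(mh)^{1/2}\le Ce^{-\gamma\tau/2}.
\]
The proposition follows, with a smaller $\gamma$.
\end{proof}

\section{Proof of Theorem \ref{T.main}}\label{S:proof}

\subsection{convergence of the boosted solutions}\label{ss:conv}
We first prove \eqref{rate} and \eqref{H1conv} for the fixed direction $\omega$, with $u_\infty=G(|y-\xi|^2-ab)$ and $\xi$ as in Proposition \ref{P.one}. We show in Section \ref{ss:diff} that $\xi=-\nabla f(\omega)$.

Redefine $U=q_\xi$ and $w=\phi-q_\xi$, for all $\beta\in\R$. Then \eqref{weq} holds with $\cR=0$. We apply \eqref{redshift} with $L>0$ and $\chi=e^{\nu\beta}$ on $[-L,0]$, where $\nu$ is large. The region $\beta\ge0$ is treated as in Lemma \ref{L.diff}, and now $\ell\le Ce^{-2\gamma\tau}$. For $\beta\le0$ we have $\chi-\beta\chi'\ge\chi$ and $\chi'=\nu\chi$. Since $G$ and $G'$ are bounded and $V$ is a quartic with positive leading coefficient,
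\[
H\ge c\Big(\|w\|_{H^1}^2+\int w^4\,dy\Big)-C\|w\|^2,\qquad|U_\beta\cN|\le C(w^2+w^4).
\]
For large $\nu$, the terms $w^4$ are absorbed by $\chi'H$. The remaining unfavorable terms are bounded by a constant, independent of $\nu$, times
\[
(\chi\|w\|^2)\big|_{\beta=-L}+\frac\nu2\int_{-L}^0\chi\|w\|^2\,d\beta\ \le\ \|w(\tau,0)\|^2+\frac2\nu\int_{-L}^0\chi\|w_\beta\|^2\,d\beta .
\]
This inequality follows by integrating $(\chi\|w\|^2)_\beta\ge\frac\nu2\chi\|w\|^2-\frac2\nu\chi\|w_\beta\|^2$. Thus, for $\nu$ large enough, the quantities
\[
m_L=\int_{-L}^\infty\chi\|w_\beta\|^2\,d\beta,\qquad h_L=h+\int_{-L}^0\chi\|w\|_{H^1}^2\,d\beta
\]
satisfy $m_L'+c(m_L+h_L)\le Ce^{-2\gamma\tau}$, with $c$ independent of $L$. After decreasing $\gamma$ we obtain
\[
m_L(\tau)+\int_\tau^{\tau+1}h_L\le C_Le^{-2\gamma\tau}.
\]
With Proposition \ref{P.one}, this proves \eqref{rate}. It also shows that $u_\lambda$, $\partial_bu_\lambda$ and $\nabla_yu_\lambda$ converge in $L^2(\cK\times\R^{n-1})$ for every compact $\cK\subset\{a>0\}$.

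It remains to consider $\partial_au_\lambda$. Write $A^\lambda,W^\lambda$ for the quantities $A,W$ of $u_\lambda$, where $\lambda\le\infty$. By the above and \eqref{GN}, $W^\lambda\to W^\infty$ in $L^1_{loc}(\{a>0\})$. By \eqref{cons},
\[
A^\lambda(a,b)=A^\lambda(a,0)-\partial_a\int_0^bW^\lambda(a,b')\,db' ,
\]
and by \eqref{ap4}, $A^\lambda(\cdot,0)\to0=A^\infty(\cdot,0)$ in $L^1_{loc}(0,\infty)$. So $A^\lambda\to A^\infty$ as distributions. Hence $\zeta\,\partial_au_\lambda$ converges weakly in $L^2$ to $\zeta\,\partial_au_\infty$, and the norms converge, for every $\zeta(a,b)\in C_c^\infty(\{a>0\})$. This proves \eqref{H1conv}.

\subsection{the alternative}
Suppose that $f(\omega')=\infty$. In the notation of Section \ref{ss:K}, for the direction $\omega'$, we have $K_a\le0$ everywhere. The time $t=0$ corresponds to $a=-b$, so
\[
\int_{-b}^\infty A(a,b)\,da\le-K_a(-b,b)=P(0,-b,\omega')\le C .
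\]
Integrating over $-R<b<2T+R$ and using \eqref{support}, we get
\beq\label{anec}
\int_0^T\!\!\int(u_t+\omega'\cdot\nabla u)^2\,dx\,dt\le C(1+T).
\eeq
If $f\equiv\infty$, we sum this over the $2n$ signed coordinate directions to obtain \eqref{bounded}.

Suppose that $f(\omega)<\infty$ for some other direction $\omega$. In the coordinates attached to $\omega$,
\[
\partial_t+\omega'\cdot\nabla=(1+\omega\cdot\omega')\partial_a+(1-\omega\cdot\omega')\partial_b+\omega'\cdot\nabla_y,\qquad\omega\cdot\omega'<1 .
\]
Consider the region $\{\lambda<a<2\lambda,\ |b|<1/\lambda,\ |y|<1\}$, which lies in $\{0<t<2\lambda\}$ for large $\lambda$. Boosts preserve volume, so by \eqref{H1conv} the integral of $(u_t+\omega'\cdot\nabla u)^2$ over this region is at least $c\lambda^2$. This contradicts \eqref{anec}.

Thus $f$ is either infinite everywhere or finite everywhere. By Lemma \ref{L.f}, the second case occurs exactly when $P$ takes a negative value, and then $f$ is bounded. We assume from now on that this is the case.

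\subsection{the interior of the cone}
We prove \eqref{spread} by showing that the wall accounts for almost all of the available energy. Let $\tilde e=e(u)+\Lambda$. Then
\[
\tilde e\ge\tfrac12|Du|^2+c\big((u-1)^2+(u-1)^4\big),
\]
and with $v_n$ denoting the volume of the unit ball of $\R^n$,
\beq\label{total}
\int_{\{|x|<t+R\}}\tilde e\,dx=E+\Lambda v_n(t+R)^n .
\eeq
Define
\[
I(\omega,T)=\frac1{T^2}\int_T^{2T}\!\!\int_{\{|y|<1,\ z>t-C_1\}}\tfrac12|Du|^2\,dx\,dt .
\]
Boost by $\lambda=T$. For large $T$ the domain of integration then contains any given compact subset of $\{2<a<4,\ |y|<1\}$. Since $\frac12|Du|^2\ge u_b^2$ and $dt\,dz=\frac12da\,db$, \eqref{H1conv} and Lemma \ref{L.latent} give
\[
\liminf_{T\to\infty}I(\omega,T)\ge\frac12\int_2^4\!\!\int_{|y|<1}\int_\R a^2\,G'(|y-\xi|^2-ab)^2\,db\,dy\,da=\frac{3\Lambda v_{n-1}}{2n}.
\]
A point $x$ with $|x|=t+O(1)$ belongs to the domain of integration for a set of directions $\omega$ of measure at most $(1+o(1))v_{n-1}t^{1-n}$. So by the theorems of Fubini and Fatou, and since $|S^{n-1}|=nv_n$,
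\[
\liminf_{T\to\infty}\frac1{T^2}\int_T^{2T}t^{1-n}\int_{\{t-C_1<|x|<t+R\}}\tilde e\,dx\,dt\ge\tfrac32\Lambda v_n .
\]
By \eqref{total}, the same expression with the inner integral taken over $\{|x|<t+R\}$ tends to $\frac32\Lambda v_n$. Hence $\mathcal E(t):=\int_{\{|x|<t-C_1\}}\tilde e\,dx$ satisfies
\[
\int_T^{2T}t^{1-n}\mathcal E(t)\,dt=o(T^2).
\]
But $\mathcal E$ is nondecreasing, because $\tilde e\ge|u_t||\nabla u|$. So $\mathcal E(T)=o(T^n)$. In the shell $t-C_1<|x|<t+R$, \eqref{total} and H\"older's inequality give $\int(1+u^2)\,dx=O(t^{n-1/2})$. This proves \eqref{spread}.

\subsection{differentiability of $f$}\label{ss:diff}
We may assume $n\ge2$. Fix $\omega_0$, and translate spacetime so that the limiting bubble for $\omega_0$ becomes $\bar u:=G(|x|^2-t^2)$. A translation by $(t_0,x_0)$ replaces $f(\omega)$ by $f(\omega)-t_0+x_0\cdot\omega$. So $f(\omega_0)=0$ after the translation, and we must prove that $f(\omega)=o(|\omega-\omega_0|)$. For unit vectors $e\perp\omega_0$ and $\theta>0$, put
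\[
\omega_\theta=\cos\theta\,\omega_0+\sin\theta\,e,\qquad r(\theta)=-f(\omega_\theta)/\theta .
\]
We show that $r(\theta)\to0$ as $\theta\to0$, uniformly in $e$. In the sequences below, $e$ may depend on $k$.

By the {\em $(\omega,\lambda)$-coordinates} of $(t,x)$ we mean
\[
(a,b,y)=\big((t+x\cdot\omega)/\lambda,\ \lambda(t-x\cdot\omega),\ x-(x\cdot\omega)\omega\big).
\]
In each such system $\bar u=G(|y|^2-ab)$. Proposition \ref{P.apriori} and Lemma \ref{L.notsmall} hold in these coordinates with uniform constants, with $b-\lambda f(\omega)$ in place of $b$.

Fix $\nu>0$ and let $\lambda=\nu/\theta$. Identify $\omega_\theta^\perp$ with $\omega_0^\perp$ by the rotation in the plane of $\omega_0$ and $e$. The transition from $(\omega_0,\lambda)$- to $(\omega_\theta,\lambda)$-coordinates is a Lorentz transformation, and as $\theta\to0$ it converges to
\[
(a,b,y)\mapsto\big(a,\ b-\nu\,y\cdot e+\tfrac14\nu^2a,\ y-\tfrac12\nu a\,e\big).
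\]
By \eqref{H1conv}, $u\to\bar u$ in $L^2_{loc}(\{a>0\})$ in both systems. Note that $\lambda f(\omega_\theta)=-\nu r(\theta)$.

{\bf Step 1: $\liminf r\ge0$.} Suppose $r(\theta_k)\le-c<0$ and $\theta_k\to0$. Apply \eqref{ap2} in the direction $\omega_{\theta_k}$ and pass to the limit. We find that $\|\bar u(a,b)\|\le\eta$ whenever $b\le0$ and $a>M(\eta)/(\nu c)$. For small $\eta$ this is false on $b=0$.

{\bf Step 2.} We claim that
\beq\label{claim}
\mbox{if $\theta_k\to0$ and $r(2\theta_k)\le r(\theta_k)+1$, then $\limsup r(\theta_k)\le0$.}
\eeq
We may assume $r(\theta_k)\ge0$. Use Lemma \ref{L.notsmall} and \eqref{ap5} in $(\omega_{\theta_k},\lambda_k)$-coordinates. They provide a set $\cB_k\subset\operatorname{supp}u$ of diameter at most $C$, on which
\[
1\le a\le2\Theta,\qquad-C\le b+\nu r(\theta_k)\le0,
\]
and such that $\int_{\cB_k}u^2\ge c_1>0$. Here $C$ and $c_1$ are independent of $k$ and $\nu$.

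Let $b_0,b_1,b_2$ be the $b$-coordinates for the directions $\omega_0,\omega_{\theta_k},\omega_{2\theta_k}$, all with the same $\lambda_k$. In each of the three systems $\cB_k$ has diameter at most $C_\nu$. On $\cB_k$ we have $|x|\le t+R\le C\lambda_k$, so the three $a$-coordinates differ by $O(\theta_k)$. Since $\int_{\cB_k}u^2\ge c_1$, \eqref{ap2} for the directions $\omega_0$ and $\omega_{2\theta_k}$ implies that
\[
b_0\ge-C_\nu,\qquad b_2\ge-2\nu r(2\theta_k)-C_\nu\qquad\mbox{on }\cB_k .
\]
Since $\omega_0+\omega_{2\theta}=2\cos\theta\,\omega_\theta$, we also have
\[
b_0+b_2-2b_1=2\lambda_k(1-\cos\theta_k)\,x\cdot\omega_{\theta_k}=O(\nu^2).
\]
Therefore $b_0\le2\nu\big(r(2\theta_k)-r(\theta_k)\big)+C_\nu\le C_\nu$.

So in $(\omega_0,\lambda_k)$-coordinates, $\cB_k\subset\cK\times\R^{n-1}$ for a fixed compact set $\cK\subset\{a>0\}$. By \eqref{H1conv}, $\liminf\int_{\cB_k}\bar u^2\ge c_1$. On the other hand, in $(\omega_{\theta_k},\lambda_k)$-coordinates we have $|y|^2-ab\ge\nu r(\theta_k)$ on $\cB_k$. Thus $c_1\le C\liminf G(\nu r(\theta_k))^2$. This bounds $\limsup\nu r(\theta_k)$ independently of $\nu$, and letting $\nu\to\infty$ proves \eqref{claim}.

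{\bf Step 3: $\limsup r\le0$.} By \eqref{claim}, for every $\eta>0$ there is $\theta_\eta>0$ such that
\[
r(\theta)\le\max\{\eta,\ r(2\theta)-1\}\qquad\mbox{for all $\theta\le\theta_\eta$ and all $e$.}
\]
Since $f$ is bounded, so is $r$ on $[\theta_\eta,2\theta_\eta]$. Iterating, we conclude that $r(\theta)\le\eta$ for all sufficiently small $\theta$.

Undoing the translation, we see that $f$ is differentiable at $\omega_0$ and that $\nabla f(\omega_0)=-\xi$. This completes the proof of Theorem \ref{T.main}. \qed

\section{Proofs of Propositions \ref{P.ucp} and \ref{P.liouville}}\label{S:rigid}

\subsection{unique continuation}
We prove Proposition \ref{P.ucp}. A local result of this kind is in \cite{IK}.

{\bf Step 1.} Extend $v$ by zero outside $\Omega$, and in case (ii) do the same with $p$. Let $\zeta_\eta(a)=\zeta(a/\eta)$, where $\zeta$ is smooth, vanishes near $(-\infty,0]$, and equals $1$ on $[1,\infty)$. For a test function $\varphi$ supported in $\{b<0\}$,
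\[
\Box(\zeta_\eta\varphi)=\zeta_\eta\Box\varphi+4\zeta_\eta'\varphi_b,
\]
and $\int v\,\zeta_\eta'\varphi_b\to0$ as $\eta\to0$, because $\|v\|^2\le Ca|b|$. So $\Box v+pv=0$ in $\{b<0\}$. The same argument with a cutoff in $b$ shows that the equation holds on all of $\R^{1+n}$. In case (ii), $v\in H^1_{loc}(\R^{1+n})$, since its traces on $\partial\Omega$ vanish.

{\bf Step 2.} Suppose $v\ne0$. The function
\[
\psi=(1+a)(1-b)+\tfrac12|y|^2
\]
is proper on $\bar\Omega$, so it attains its minimum over $\operatorname{supp}v$ at some point $X_0$. The level surface of $\psi$ through $X_0$ is noncharacteristic, since
\[
4\psi_a\psi_b-|\nabla_y\psi|^2=-4(1+a)(1-b)-|y|^2<0 .
\]
Holmgren's theorem \cite[Theorem 8.6.5]{H1} says that a distribution solution of an equation with analytic coefficients, vanishing on one side of a noncharacteristic surface, vanishes near that surface. This is a contradiction in case (i).

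{\bf Step 3.} In case (ii) we check pseudoconvexity. Along a null line we have $\dot a\dot b=|\dot y|^2$, and so
\[
\ddot\psi=-2\dot a\dot b+|\dot y|^2=-|\dot y|^2 .
\]
If $\dot y=0$, then exactly one of $\dot a,\dot b$ is nonzero, and the line is not tangent to the level surface. Hence $\ddot\psi<0$ along every null line tangent to the surface at $X_0$. For a noncharacteristic surface and a real second-order operator, this is strong pseudoconvexity.

H\"ormander's Carleman estimate \cite[Theorem 28.2.3, Proposition 28.3.3 and the proof of Theorem 28.3.4]{H4} then gives the following. There are a bounded neighborhood $O$ of $X_0$ and a smooth function $\varphi$, with $\varphi(X_0)=0$ and $\varphi<0$ at all other points of $O\cap\{\psi\ge\psi(X_0)\}$, such that
\beq\label{carleman}
s\|e^{s\varphi}Dg\|_{L^2(O)}^2+s^3\|e^{s\varphi}g\|_{L^2(O)}^2\le C\|e^{s\varphi}\Box g\|_{L^2(O)}^2
\eeq
for all $g\in C_c^\infty(O)$ and all large $s$. By mollification, \eqref{carleman} holds for $g\in H^1$ with compact support in $O$ and $\Box g\in L^2$. Since $H^1_{a,y}\subset L^6_{a,y}$, we have
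\[
\|p\,e^{s\varphi}g\|_{L^2(O)}^2\le C\|e^{s\varphi}g\|_{H^1(O)}^2,
\]
which is at most $C/s$ times the left-hand side of \eqref{carleman}. So for large $s$ we may replace $\Box$ by $\Box+p$ in \eqref{carleman}.

Take $g=\zeta v$, where now $\zeta\in C_c^\infty(O)$ equals $1$ near $X_0$. Then $(\Box+p)g=[\Box,\zeta]v$ belongs to $L^2$ and is supported in $\{\varphi\le-c\}$ for some $c>0$. Letting $s\to\infty$ shows that $g=0$ in $\{\varphi>-c\}$. This contradicts $X_0\in\operatorname{supp}v$. \qed

\subsection{bounded solutions of the linearized equation}
We prove Proposition \ref{P.liouville}. After mollifying in $\tau$, we may assume that $v$ and all its $\tau$-derivatives are bounded in $\cX$, uniformly for $\tau\in\R$. Let $\cL=\cL_0+V''(q)$.

{\bf Step 1.} As a function on $\R^{n+1}$, $v(\tau)$ is tempered and belongs to $H^1_{loc}$. It satisfies
\[
(1-\Delta_X)v=4v_{\tau\beta}+(1-V''(q))v
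\]
away from the axis, and hence everywhere, as the axis has zero capacity. The right-hand side is bounded in $L^2$. So $v$, and likewise each of its $\tau$-derivatives, is bounded in $H^2(\R^{n+1})$.

Put $g=v_\tau$, which also solves \eqref{lin}. The function $S(\tau)=\la\cL v,v\ra=4\la g_\beta,v\ra$ is bounded, and
\beq\label{Sprime}
S'=2\la\cL v,g\ra=8\la g_\beta,g\ra=-4\|g(\tau,0)\|^2 .
\eeq
Thus $\int_\R\|g(\tau,0)\|^2\,d\tau<\infty$.

{\bf Step 2.} Let $|\tau_k|\to\infty$. Along a subsequence, $g(\tau_k+\tau)$ converges weakly in $H^2(\R^{n+1})$, for every $\tau$, to a solution $\tilde g$ of \eqref{lin} that vanishes at $\beta=0$. Since $\tilde g_\beta$ is bounded in $\cH$, we have $\|\tilde g(\tau,\beta)\|^2\le C\beta=Ca|b|$. In the coordinates $(a,b,y)$, equation \eqref{lin} reads
\[
\Box\tilde g+V''\big(G(|y|^2-ab)\big)\tilde g=0,
\]
and the potential is analytic. By Proposition \ref{P.ucp}(i), $\tilde g=0$. Hence $g(\tau)\rightharpoonup0$ in $H^2(\R^{n+1})$ as $|\tau|\to\infty$, and $\tilde F:=(1-V''(q))g$ tends to $0$ strongly in $\cH$.

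{\bf Step 3.} For smooth, compactly supported functions $k(\beta,y)$, integration by parts gives
\[
\la(\cL_0+1)k,k_\beta\ra=-2\|k_\beta\|_\cH^2-\tfrac12\|k(0,\cdot)\|_{H^1}^2\le-2\|k_\beta\|_\cH^2 .
\]
Since $2k_\beta$ is the angular component of the Hessian of $k$ in $X'$, the inequality extends by density to all $k\in H^2(\R^{n+1})$ that are radial in $X'$. Pairing $4g_{\tau\beta}=(\cL_0+1)g-\tilde F$ with $g_\beta$, we obtain
\[
\frac d{d\tau}\|g_\beta\|_\cH^2+\tfrac12\|g_\beta\|_\cH^2\le C\|\tilde F\|_\cH^2 .
\]
As $g_\beta$ is bounded in $\cH$, we may integrate from $\tau=-\infty$. By Step 2, $\|g_\beta\|_\cH\to0$ as $\tau\to\pm\infty$.

It follows that $S\to0$ at both ends, and so by \eqref{Sprime} $g$ vanishes at $\beta=0$. Applying Proposition \ref{P.ucp}(i) as in Step 2, we get $g=0$. Thus $v$ is independent of $\tau$ and $\cL v=0$. By \eqref{kernel}, and since $v$ is radial in $X'$, we conclude that $v=\zeta\cdot\nabla_yq$. This holds for every mollification of the original solution, and therefore for the solution itself. \qed

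\end{document}
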